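\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\MaxR}{MaxR}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\title[Maximal tensor rank up to a constant]{The maximal rank of cubical
three-way tensors up to an additive constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 15A69; Secondary 14N07}
\keywords{Tensor rank, maximal rank, generic rank, Segre varieties, normal forms}

\begin{document}
\begin{abstract}
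Over the reals and over any algebraically closed field, the largest rank
in format $n\times n\times n$ is shown to be $n^2/3+2n/9+O(1)$. It
therefore exceeds the generic rank by a bounded amount. The same holds for
formats whose dimensions have bounded differences. For these formats this
sharpens the estimate $n^2/3+O(n^{3/2})$ of Buczy\'nski and Micha{\l}ek.
We construct a linear subspace of codimension about $3n^2$ which bounds the
rank of every tensor whose orbit meets it transversally. We then move
tensors of high rank into such a subspace by a change of bases.
\end{abstract}
\maketitle

\section{Introduction}

Does the parameter count that predicts the rank of a general tensor also
govern the worst tensor? Buczy\'nski and Micha{\l}ek \cite{BM} recently
showed that it gives the correct leading term. We prove that in cubical
formats it is correct up to an additive constant.

Throughout, $\F$ is either $\R$ or an algebraically closed field of any
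characteristic. The rank of a tensor $T$ over $\F$ is denoted by $R_\F(T)$,
and its largest value on $\F^{n_1}\otimes\F^{n_2}\otimes\F^{n_3}$ by
$\MaxR_\F(n_1,n_2,n_3)$. The parameter count is
\[
 \Pi(n_1,n_2,n_3)=\frac{n_1n_2n_3}{n_1+n_2+n_3-2}.
\]

\begin{theorem}\label{thm:main}
For every $E\ge0$ there is a constant $\kappa=\kappa(\F,E)$ such that
\begin{equation}\label{eq:main}
 \Pi(n_1,n_2,n_3)\le\MaxR_\F(n_1,n_2,n_3)\le\Pi(n_1,n_2,n_3)+\kappa
\end{equation}
whenever the positive integers $n_1,n_2,n_3$ differ pairwise by at most
$E$. In particular,
\[
 \MaxR_\F(n,n,n)=\frac{n^2}{3}+\frac{2n}{9}+O(1).
\]
\end{theorem}

The maximal border rank lies between $\Pi$ and $\MaxR_\F$. Thus in format
$n\times n\times n$ the \emph{difference} between maximal rank and maximal
border rank is bounded. We do not compute $\kappa$, and we do not decide
whether maximal and generic rank eventually coincide. Formats with unequal
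limiting proportions are not covered by the theorem.

\subsection*{Earlier bounds}
By the work of Strassen and Lickteig \cite{Lickteig,Strassen}, the generic
rank in format $n\times n\times n$ over an algebraically closed field is
$\lceil\Pi(n,n,n)\rceil$ for $n\ne3$. Twice the generic rank is an upper
bound for the maximal rank, by Blekherman and Teitler \cite{BT}. Over $\R$
and $\C$ the better bound $n(n+1)/2$ goes back to \cite{AL,AS,SMS}. The
strongest previous result known to us is \cite[Thm~1.1]{BM}: for fixed
$a,b,c>0$,
\begin{equation}\label{eq:BM}
 \MaxR_\F(\lfloor an\rfloor,\lfloor bn\rfloor,\lfloor cn\rfloor)
 =\frac{abc}{a+b+c}n^2+O_{a,b,c}(n^{3/2}).
\end{equation}
For $a=b=c$, Theorem~\ref{thm:main} determines the second term and lowers
the error from $O(n^{3/2})$ to $O(1)$. Formula \eqref{eq:BM} is also an
ingredient of our proof.

\subsection*{The argument}
The starting point is the criterion of \cite[Lemma~2.1]{BM}: if zero has an
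$r$-term decomposition at which the differential of the sum is surjective,
then all tensors have rank at most $r$. One cannot expect this alone to give
\eqref{eq:main}. A decomposition of zero remains one after a change of
bases, so about $3n^2$ of its parameters, the equivalent of $n$ summands,
are lost. We recover them by changing the bases for the tensor that is to
be decomposed.

Section~\ref{sec:criterion} extends the criterion to proper subspaces, which
we call absorbing. Section~\ref{sec:construction} builds an absorbing
subspace of codimension about $3n^2$ from $\Pi+O(1)$ summands.
Section~\ref{sec:normal} moves a tensor into such a subspace, provided
certain block matrices of its slices have full rank.
Section~\ref{sec:proof} shows that tensors of high rank meet this condition
once boundedly many slices are removed. Appendix~\ref{app:tangents} contains
the spanning statements used in the construction.

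\section{An absorbing subspace bounds tensor rank}\label{sec:criterion}

Let $W=A\otimes B\otimes C$, with factors of dimensions $n_1,n_2,n_3$. We
usually omit the sign $\otimes$, so that $abC$ means $a\otimes b\otimes C$.
By analogy with the lines of an array, we call $Abc$, $aBc$ and $abC$ an
\emph{$A$-line}, a \emph{$B$-line} and a \emph{$C$-line}. Their sum is the
\emph{tangent space} of the triple $(a,b,c)$. Put $Y=A\times B\times C$ and
\[
 \Phi_r:Y^r\longrightarrow W,\qquad
 (a_\nu,b_\nu,c_\nu)_\nu\longmapsto\sum_{\nu=1}^r a_\nu b_\nu c_\nu .
\]
The image of $\mathrm d\Phi_r$ is the sum of the $r$ tangent spaces.

A \emph{family} is a polynomial map $f:Z\to W$, where $Z$ is Zariski-open in
an affine space. It \emph{crosses} a linear subspace $L\subseteq W$ if some
$z\in Z(\F)$ satisfies $f(z)\in L$ and $L+\im\mathrm df_z=W$. We call $L$
\emph{$r$-absorbing} if, for every family $f$ crossing $L$, the family
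$f+\Phi_r$ on $Z\times Y^r$ crosses the zero subspace. Write
$\mathfrak g=\End A\oplus\End B\oplus\End C$, acting on $W$ as a Lie algebra.

\begin{lemma}[Rank criterion]\label{lem:criterion}
If $L$ is $r$-absorbing, $T\in L$, and $L+\mathfrak gT=W$, then
$R_\F(T)\le r$.
\end{lemma}
\begin{proof}
The family $g\mapsto gT$ on $\GL(A)\times\GL(B)\times\GL(C)$ crosses $L$.
Hence $gT+\Phi_r(y)=0$ for some $g$ and $y$ over $\F$.
\end{proof}

Directly from the definition, the zero subspace is $0$-absorbing, and every
subspace of an $r$-absorbing space is $r'$-absorbing for all $r'\ge r$. Two
further rules follow from the openness argument used in \cite{BM}.

\begin{lemma}[Extension and limits]\label{lem:rules}
\leavevmode
\begin{enumerate}
\item Let $L$ be $r$-absorbing, and let $y\in Y^t$ satisfy $\Phi_t(y)\in L$.
Then $L+\im\mathrm d\Phi_t|_y$ is $(r+t)$-absorbing.
\item Let $w_1(\eps),\dots,w_q(\eps)\in W$ depend polynomially on $\eps$. If
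their span is $r$-absorbing for all $\eps\ne0$, then it is $r$-absorbing for
$\eps=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Psi(\cdot,\eps)$ be a polynomial map from an open subset of an affine
space to a vector space $V$, depending polynomially on $\eps$. We claim that
if $\Psi(\cdot,0)$ has a zero over $\F$ with surjective differential, then so
does $\Psi(\cdot,\eps)$ for some $\eps\ne0$. Indeed, restrict the map
$(\Psi,\eps)$ to the open set where its differential is surjective. The image
of its $\F$-points contains a neighbourhood of $(0,0)$ in $V\times\F$. Over
$\R$ this is the submersion theorem, and otherwise it is the openness of
smooth morphisms. The neighbourhood contains some $(0,\eps)$ with $\eps\ne0$.

For (1), let $f$ cross $L+\im\mathrm d\Phi_t|_y$. Apply the claim with
$V=W/L$ to
\[
 \Psi(z,v,\eps)=f(z)+\frac{\Phi_t(y+\eps v)-\Phi_t(y)}{\eps}.
\]
Since $\Phi_t(y)\in L$, the family $f+\eps^{-1}\Phi_t$ crosses $L$ for some
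$\eps\ne0$. Rescaling one factor of each summand, we see that $f+\Phi_t$
crosses $L$. So $f+\Phi_{t+r}$ crosses zero.

For (2), let $f$ cross the span at $\eps=0$. The claim, applied to
$\Psi(z,\lambda,\eps)=f(z)+\sum_i\lambda_iw_i(\eps)$, shows that $f$ crosses
the span for some $\eps\ne0$.
\end{proof}

In particular, any line can be added to an absorbing space at the cost of
two summands $abc$ and $-abc$.

\section{Construction of an absorbing subspace}\label{sec:construction}

Let $p$ be a positive multiple of $1260$, let $k=2p$, and let $m\ge3$ and
$s\ge1$ be integers. The indices $i,j,l$ run from $1$ to $s$. A \emph{frame}
with parameters $p,m,s$ consists of the following data.
\begin{itemize}
\item Decompositions $A=A_0\oplus\bigoplus_iA_i$, $B=B_0\oplus\bigoplus_iB_i$
and $C=C_0\oplus\bigoplus_iC_i$, where $A_i,B_i,C_i$ have dimension $k$.
\item Splittings $B_i=B_i'\oplus B_i''$ into parts of dimension $p$.
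\item Splittings $A_0=A_\bullet\oplus A_\circ$ and
$C_0=C_\bullet\oplus C_\circ$ with $\dim A_\bullet=\dim C_\bullet=m$.
\item Subspaces $M_j''\subseteq A_\bullet B_j''$ and
$M_j'\subseteq B_j'C_\bullet$ of codimension $3p$, each spanned by matrices
of rank one.
\end{itemize}
Let $d_A,d_B,d_C$ be the dimensions of $A_0,B_0,C_0$. The frame splits $W$
into blocks. The \emph{subspace of the frame}, denoted by $L$, is obtained
from the sum of all blocks by the replacements
\[
 A_\bullet B_j''C_i\ \rightsquigarrow\ M_j''C_i,\qquad
 A_iB_j'C_\bullet\ \rightsquigarrow\ A_iM_j'\qquad(i\ne j).
\]
By \emph{reflection} we mean the exchange of $A$ with $C$, and of single with
double primes.

\begin{proposition}[Absorption]\label{prop:absorption}
Given $p,m,E$, there is $d_*$ with the following property. If $d_A,d_B,d_C$
are at least $d_*$ and differ pairwise by at most $E$, then $L$ is
$r$-absorbing for some $r\le\Pi(n_1,n_2,n_3)+O(1)$. The implied constant
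depends only on $p,d_A,d_B,d_C$.
\end{proposition}

The construction begins with a spanning cancellation in the sense of
\cite[Section~3]{BM}, together with two Gale dual configurations.

\begin{lemma}[Lifted cancellation]\label{lem:lift}
For every sufficiently large even $N$ there are vectors
$a_\nu,c_\nu\in\F^k$, $b_\nu=b_\nu'+b_\nu''\in\F^p\oplus\F^p$ and
$\hat a_\nu,\hat c_\nu\in\F^{N-k^2}$, for $1\le\nu\le N$, such that:
\begin{enumerate}
\item the sums $\sum a_\nu b_\nu c_\nu$, $\sum\hat a_\nu b_\nu c_\nu$ and
$\sum a_\nu b_\nu\hat c_\nu$ are zero;
\item each of $(a_\nu b_\nu)$, $(a_\nu c_\nu)$, $(b_\nu c_\nu)$ spans
$\F^k\otimes\F^k$;
\item each of $(\hat a_\nu b_\nu'')$, $(\hat a_\nu c_\nu)$,
$(b_\nu'\hat c_\nu)$, $(a_\nu\hat c_\nu)$ spans a space of dimension $N-k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $N/2$ triples $(a,b,c)$, with all coordinates nonzero, on which no
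nonzero polynomial of degree at most three vanishes identically. Add the
triples $(-a,b,c)$. This gives (2) and the first sum in (1). The vectors
$(Q(b_\nu,c_\nu))_\nu$, with $Q$ bilinear, form a subspace of $\F^N$ of
dimension $k^2$. Let $\hat a_\nu$ be the class of the $\nu$th coordinate
vector modulo this subspace. Define $\hat c_\nu$ likewise from the pairs
$(a_\nu,b_\nu)$. The other two sums in (1) vanish by construction.

Suppose $\sum\lambda_\nu\hat a_\nu b_\nu''=0$. For two distinct coordinates
$\beta_1,\beta_2$ of $b''$, there are then bilinear forms $Q_1,Q_2$ with
$\lambda_\nu\beta_u(b_\nu)=Q_u(b_\nu,c_\nu)$. The cubic
$Q_1\beta_2-Q_2\beta_1$ vanishes on all triples, so it is zero. Hence
$Q_1=\beta_1\gamma$ for a linear form $\gamma$ in $c$, and
$\lambda_\nu=\gamma(c_\nu)$. Conversely, every such $\lambda$ is a relation.
The space of relations thus has dimension $k$. The same argument applies to
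the other three families.
\end{proof}

Below, \emph{general} means lying in a suitable nonempty Zariski-open subset
of the affine space of parameters. As $\F$ is infinite, finitely many such
conditions can be met at once. To prove that general vectors span a given
block it suffices to find one spanning choice, and different blocks may be
checked with different choices. Most of our summands will be supported on two
block indices, an arrangement suggested by the treatment of cubics in
\cite{BO}.

\begin{proof}[Proof of Proposition~\ref{prop:absorption}]
For a positive integer $g$, put $N=(g+1)k$, $D=N-k^2$, $h=(4m-9)/6$, and
\begin{gather*}
 x=\frac g2+\frac{2d_B-d_A-d_C+6m-7}{36},\qquad z=8x-3g,\\
 y_A=\frac{d_A-m}3-3x,\qquad y_C=\frac{d_C-m}3-3x .
\end{gather*}
These numbers lie in $\frac1{36}\Z$. Substitution gives
\begin{align}
 (x+y_C-h-\tfrac23+z)+(x+y_A-h+z)&=\tfrac23d_B,\label{eq:count1}\\
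 2x+(x+y_C)&=\tfrac13(d_C-m),\label{eq:count2}\\
 2(y_C+g)+(x+y_C+z+g)&=d_C-m,\label{eq:count3}\\
 (g+1)+2x+y_A+y_C+z&=\tfrac29(d_A+d_B+d_C+1).\label{eq:count4}
\end{align}
Equations \eqref{eq:count2} and \eqref{eq:count3} also hold with $A$ in place
of $C$. Let $v_0$ be the constant of Lemma~\ref{lem:three}. First fix $g$,
depending on $p,m,E$, so that Lemma~\ref{lem:lift} applies and $x,z\ge v_0$.
Then fix $d_*$ so that $y_A,y_C\ge v_0+N+m$. Choose bases in all blocks.

\emph{Step 1: the first summands.}
Fix $\eps\ne0$. The space
\[
 W_0=AB_0C_0+A_0BC_0+A_0B_0C
\]
is a sum of $O(1)$ lines, so it is $O(1)$-absorbing. For each $i$, place the
triples of Lemma~\ref{lem:lift} in $A_i\times B_i\times C_i$, and choose
general linear maps $\phi_i:\F^D\to A_\circ$ and $\psi_i:\F^D\to C_\circ$.
The tensors of \emph{type $0$} and index $i$ are
\[
 (\phi_i(\hat a_\nu)+\eps a_\nu)\,b_\nu\,(\psi_i(\hat c_\nu)+\eps c_\nu),
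 \qquad 1\le\nu\le N .
\]
Their sum lies in $W_0$, so Lemma~\ref{lem:rules}(1) lets us add their
tangent spaces. By Lemma~\ref{lem:lift}(2), the variations in $A_0$, $B_0$
and $C_0$ give $A_0B_iC_i$, $A_iB_0C_i$ and $A_iB_iC_0$ modulo $W_0$. The
variations in $A_i$ then give $A_iB_iC_i$. Our absorbing space now contains
\[
 W_1=\sum_i(A_0+A_i)(B_0+B_i)(C_0+C_i)\supseteq W_0 .
\]
It also contains the $C$-lines of type $0$. Consequently, for
$\xi\in\sum_iA_iB_i$ and $c\in C$, the tensor $\xi c$ is congruent modulo this
space to an element of $A_0Bc$, which has rank at most $d_A$. By reflection,
$a\xi$ is congruent to a tensor of rank at most $d_C$ whenever $a\in A$ and
$\xi\in\sum_iB_iC_i$.

\emph{Step 2: further summands with one index.}
For each $i$, take the tensors of types $1$--$6$ in the following table. They
lie in $W_1$, so we may add their tangent spaces. The last three columns are
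explained in Step~4.
{\small
\[
\renewcommand{\arraystretch}{1.25}\setlength{\arraycolsep}{3pt}
\begin{array}{c|c|c|ccc}
 \text{type}&\text{tensor}&\text{number}&A&B&C\\ \hline
 0&(a_0+\eps a)b(c_0+\eps c)&N&Abc_0&\text{mixed}&a_0bC\\
 1&a(b_0+\eps b'')c_0&xk&Ab''c_0&aBc_0&ab_0C\\
 2&a(b_0+\eps b')c_0&(y_C-h-\frac23)k&Ab'c_0&aBc_0&ab_0C\\
 3&(a_\bullet+\eps a)b'c_0&mp/3&Ab'c_0&aBc_0&a_\bullet b'C\\
 4&(a_*+\eps a)(b'+b_*)c_0&(m-3)p&A(b'+b_*)c_0&aBc_0&a_*(b'+b_*)C\\
 5&ab'c_0&2k/3&Ab'c_0&aBc_0&ab'C\\
 6&(a_0+\eps a)b_0(c_0+\eps c)&zk&Ab_0c&\text{mixed}&ab_0C
\end{array}
\]}%
Row $0$ repeats the tensors of Step~1. In the other rows, the vectors
$a,b',b'',c,a_0,b_0,c_0,a_\bullet$ are general in
$A_i,B_i',B_i'',C_i,A_\circ,B_0,C_\circ,A_\bullet$, respectively, and are
chosen independently for every tensor. The products $a_*b_*$ run through a
basis of $M_i''$.

We also add the reflected types $\bar1,\bar2,\bar3,\bar4$, in the same numbers,
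except that type $\bar2$ occurs $(y_A-h)k$ times. For each index there are
thus $y_Ck$ tensors of types $2$--$5$, and $y_Ak$ of types $\bar2$--$\bar4$.

\emph{Step 3: summands with two indices.}
Put $\rho=k^2/3$. For $1\le\mu\le\rho$ choose general vectors
$a_{j\mu},c_{i\mu}\in\F^k$ and $b_\mu',b_\mu''\in\F^p$. Write $[v]_i$ for the
copy of $v$ in the appropriate space $A_i$, $B_i'$, $B_i''$ or $C_i$. For all
$i,j$, including $i=j$, set
\[
 t_{ij\mu}=[a_{j\mu}]_i\,\bigl([b_\mu']_i+[b_\mu'']_j\bigr)\,[c_{i\mu}]_j .
\]
Fix $\mu$ and suppress it. Expanding in coordinates, we have
\[
 \sum_{i,j}[a_j]_i[b']_i[c_i]_j
 =\sum_{u,w=1}^k\Bigl(\sum_ic_i(w)[e_u]_i[b']_i\Bigr)
                \Bigl(\sum_ja_j(u)[e_w]_j\Bigr).
\]
The terms involving $b''$ have a reflected expansion. By the end of Step~1,
$\sum t_{ij\mu}$ is congruent to a tensor of rank at most
$\rho k^2(d_A+d_C)=O(1)$. After including that many correcting summands, we
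can apply Lemma~\ref{lem:rules}(1) and add the tangent spaces of all the
$t_{ij\mu}$.

By \eqref{eq:count4}, the total number of summands is
\[
 r=\frac{(sk)^2}3+\frac29(d_A+d_B+d_C+1)\,sk+O(1).
\]
Since $(n_1,n_2,n_3)=(sk+d_A,sk+d_B,sk+d_C)$, this is
$\Pi(n_1,n_2,n_3)+O(1)$.

\emph{Step 4: the limit.}
Steps 1--3 work for every $\eps\ne0$, with the same $r$. In each line of each
tensor in the table, discard the terms lying in $W_0$, divide by $\eps$ if
possible, and set $\eps=0$. The results are the last three columns, where
``mixed'' denotes the space $\{a_0\beta c+a\beta c_0:\beta\in B\}$. Let $L_0$
be the sum of $W_1$, these limits for all types including the reflected ones,
and the tangent spaces of the $t_{ij\mu}$. By Lemma~\ref{lem:rules}(2), $L_0$
is $r$-absorbing.

\emph{Step 5: the inclusion $L\subseteq L_0$.}
We treat the blocks in order, always modulo $W_1$ and the blocks already
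obtained.

(a) The space $A_i(B_i'+B_j'')C_j$ contains the $\rho$ general decomposable
tensors $t_{ij\mu}$. It also receives $2k/3$ general lines $ab'C_j$ from
type~$5$. By Lemma~\ref{lem:cube}, it lies in $L_0$.

(b) Let $l\ne j$. The block $A_iB_j''C_l$ receives $C$-lines through
$a_{j\mu}b_\mu''$ from the $t_{ij\mu}$, and $B$-lines through
$a_{l\mu}c_{i\mu}$ from the $t_{il\mu}$. These lines are general and
independent. Their numbers are $\rho=(2k/3)p$ and $\rho=(k/3)k$, so they span
the block by Lemma~\ref{lem:splitting}(1). Reflection gives $A_lB_j'C_i$.
Hence all blocks $A_iB_jC_l$ lie in $L_0$.

The remaining blocks outside $W_1$ have one factor in $A_0$, $B_0$ or $C_0$,
and two distinct indices. From now on $i\ne j$, so tensors of index $i$ and of
index $j$ have independent parameters.

(c) The block $A_iB_0C_j$ receives $k^2/3$ general $B$-lines from the
$t_{ij\mu}$. Types $1,2,6$ of index $i$ supply $(x+y_C-h-\frac23+z)k$ general
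$C$-lines. Types $\bar1,\bar2,6$ of index $j$ supply $(x+y_A-h+z)k$ general
$A$-lines. They span the block by \eqref{eq:count1} and
Lemma~\ref{lem:three}, with $u=1/3$ and with $B_0$ as the third factor.

(d) The block $A_iB_j''C_\circ$ receives $\rho=\frac23kp$ general $C$-lines
from the $t_{ij\mu}$. Type $1$ of index $j$ supplies $2xp$ general $A$-lines,
and types $1$--$5$ of index $i$ supply $(x+y_C)k$ general $B$-lines. They span
the block by \eqref{eq:count2} and Lemma~\ref{lem:three}, with $u=2/3$. The
block $A_iB_j''C_\bullet$ receives $\rho$ such $C$-lines as well, and $mp/3$
general $A$-lines from type $\bar3$. It is spanned by
Lemma~\ref{lem:splitting}(1). So $A_iB_j''C_0\subseteq L_0$, and by reflection
$A_0B_j'C_i\subseteq L_0$.

(e) Modulo (d), the $C$-lines of type $4$ and index $j$ give $M_j''C_i$.
Type $\bar4$ gives $A_iM_j'$.

(f) It remains to treat $A_iB_j'C_\circ$ and its reflection. Modulo (d), a
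line $A_i(b'+b'')c_0$ of index $j$ becomes $A_ib'c_0$, and a mixed space of
index $i$ yields $aB_j'c_0$. The block therefore receives $y_Ck$ general
$A$-lines from types $2$--$5$ of index $j$, and $(x+y_C+z)k$ general $B$-lines
from types $1$--$6$ of index $i$. Type $0$ adds the $A$-lines through
$b_\nu'\psi_j(\hat c_\nu)$ and the $B$-lines through
$a_\nu\psi_i(\hat c_\nu)$. By Lemma~\ref{lem:lift}(3), each of these two
families of matrices spans a space of dimension $gk$.

Take $\psi_i,\psi_j$ injective, with
$C_\circ=\im\psi_i\oplus\im\psi_j\oplus\widetilde C$. Specialize $pD-gk$ of
the general $A$-lines so that, with those of type $0$, they fill
$A_iB_j'(\im\psi_j)$. In the same way use $kD-gk$ of the general $B$-lines to
fill $A_iB_j'(\im\psi_i)$. This leaves $vp$ general $A$-lines and $wk$ general
$B$-lines, where
\[
 v=2(y_C+g)-D\ge v_0,\qquad w=x+y_C+z+g-D\ge v_0 .
\]
By \eqref{eq:count3}, $v+w=\dim\widetilde C$. Lemma~\ref{lem:three} with $u=0$
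shows that they can be chosen to span $A_iB_j'\widetilde C$. The reflected
block is treated identically, with $y_A$ in place of $y_C$.
\end{proof}

\section{A normal form}\label{sec:normal}

We regard $T\in W$ as a trilinear form on $A^*\times B^*\times C^*$. A
$q\times p$ matrix $\alpha$ with entries in $A^*$ defines a linear map
\[
 T_\alpha:(B^*)^p\longrightarrow C^q,\qquad
 \beta\longmapsto\Bigl(\sum_vT(\alpha_{uv},\beta_v,\cdot)\Bigr)_u ,
\]
with transpose $T_\alpha^*:(C^*)^q\to B^p$. These are the blow-ups of the
space of slices familiar from noncommutative rank; see \cite{DM,IQS}.

Call $T$ \emph{$p$-nonsingular towards $C$} if there are a subspace
$\Gamma\subseteq C^*$ of dimension $n_2-6p$ and a linear space $\mathcal X$ of
$p\times p$ matrices over $A^*$, of dimension $5p^2+1$, such that
\begin{equation}\label{eq:nonsingular}
 T_\alpha^*\gamma\ne0\qquad\text{for all nonzero }
 \alpha\in\mathcal X\otimes\overline\F\text{ and }
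 \gamma\in\Gamma^p\otimes\overline\F .
\end{equation}
Nonsingularity towards $A$ is defined by reflection.

\begin{proposition}[Normal form]\label{prop:normal}
Let $p$ be a positive multiple of $1260$, and let $m=p^2(5p^2+1)$. Suppose
that $n_1,n_2,n_3$ differ pairwise by at most $p$ and are at least
$2ps+m+7p$, where $s\ge1$. If $T$ is $p$-nonsingular towards both $A$ and $C$,
then some frame with parameters $p,m,s$ has $T\in L$ and $L+\mathfrak gT=W$.
\end{proposition}
\begin{proof}
Take $\Gamma$ and $\mathcal X$ as in \eqref{eq:nonsingular}, and note that
$\dim\Gamma^\perp\le7p$. Let $X\subseteq A^*$ be a subspace of dimension $m$
containing all entries of all matrices in $\mathcal X$. Write
$\overline T_\alpha$ for $T_\alpha$ followed by reduction modulo
$\Gamma^\perp$.

\emph{Claim.} Given independent $b_1,\dots,b_p\in B$ and independent
$\gamma_1,\dots,\gamma_{2p}\in\Gamma$, there are $\beta\in(B^*)^p$ and matrices
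$\alpha,\alpha'$ over $X$, of sizes $p\times p$ and $2p\times p$, such that:
\begin{enumerate}
\item $\overline T_\alpha$ is surjective and $\overline T_\alpha\beta=0$;
\item the square matrices $(\beta_v(b_w))$ and
$\bigl(\gamma_w((T_{\alpha'}\beta)_u)\bigr)$ are invertible;
\item the $3p^2$ entries of $\alpha$ and $\alpha'$ are linearly independent.
\end{enumerate}

Applying \eqref{eq:nonsingular} to $(\gamma,0,\dots,0)$ gives
$\dim T(X,\cdot,\gamma)>5p$ for every nonzero
$\gamma\in\Gamma\otimes\overline\F$. The span of the $\gamma_w$ has dimension
only $2p$. So a general $\beta_1\in B^*$ annihilates $T(X,\cdot,\gamma)$ for no
nonzero $\gamma$ in that span. The pairing $T(\cdot,\beta_1,\cdot)$ of $X$ with
the span then has rank $2p$. Hence (2) holds for some $\beta$ and some
$\alpha'$ supported in its first column. Fix this $\alpha'$. Condition (2)
depends only on the restriction of $\beta$ to a subspace $S\subseteq B^p$ of
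dimension at most $p^2+4p^2$.

We now use the finiteness argument behind Hopf's lemma on nonsingular bilinear
maps. By \eqref{eq:nonsingular}, $(\alpha,\gamma)\mapsto T_\alpha^*\gamma$
defines a morphism
\[
 \PP(\mathcal X)\times\PP(\Gamma^p)\longrightarrow\PP(B^p).
\]
It pulls $\mathcal O(1)$ back to an ample bundle, so it is finite. The
preimage of $\PP(S)$ thus has dimension less than $5p^2=\dim\PP(\mathcal X)$.
For general $\alpha\in\mathcal X$ we get $T_\alpha^*(\Gamma^p)\cap S=0$.
Dually, $\ker\overline T_\alpha$ surjects onto $S^*$, and so contains a vector
$\beta$ satisfying (2). The map $\overline T_\alpha$ is surjective by
\eqref{eq:nonsingular}.

Finally, the triples $(\alpha,\alpha',\beta)$ satisfying (1) form a vector
bundle over an open subset of the space of all pairs of matrices over $X$.
This bundle is irreducible and its $\F$-points are dense. Conditions (2) and
(3) are open and nonempty on it, which proves the claim.

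\emph{The frame.}
Reflection provides $\widetilde\Gamma\subseteq A^*$,
$\widetilde X\subseteq C^*$ and a reflected claim. Choose complements
$A_\bullet$ of $X^\perp$ and $C_\bullet$ of $\widetilde X^\perp$. Apply the
claim $s$ times. Each time, choose the $b_w$ to annihilate all covectors
$\beta_v$ found so far. Choose the $\gamma_w$ to annihilate
$C_\bullet+\Gamma^\perp$ and all components of the earlier vectors
$T_{\alpha'}\beta$. Then apply the reflected claim $s$ times in the same
manner. The lower bound on $n_1,n_2,n_3$ leaves room for all these choices.

The resulting $2ps$ covectors are independent. Extend them to a basis of $B^*$
and pass to the dual basis. Let $B_j''$ correspond to the $j$th use of the
claim, $B_j'$ to the $j$th use of its reflection, and $B_0$ to the added
covectors. Project the $2p$ components of the $j$th vector $T_{\alpha'}\beta$
to $\widetilde X^\perp$ along $C_\bullet$, and let $C_j$ be their span. These
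$2ps$ vectors are independent modulo $C_\bullet+\Gamma^\perp$. So we can choose
a complement $C_0\supseteq C_\bullet+\Gamma^\perp$ of $\bigoplus_jC_j$, and put
$C_\circ=C_0\cap\widetilde X^\perp$. Decompose $A$ by reflection.

Let $K_j''\subseteq(A_\bullet B_j'')^*$ be spanned by the $3p$ forms
$\sum_v\alpha_{uv}\otimes\beta_v$ and $\sum_v\alpha'_{uv}\otimes\beta_v$ from
the $j$th use of the claim. We call these forms of the first and of the second
kind. Let $M_j''$ be the annihilator of $K_j''$. By (3), in suitable bases it
consists of the $m\times p$ matrices in which $3p$ disjoint $p\times p$ blocks
have trace zero. It is spanned by matrices of rank one, since traceless
matrices are spanned by $e_u\otimes e_v$ and $(e_u+e_v)\otimes(e_u-e_v)$ with
$u\ne v$. Define $K_j'$ and $M_j'$ by reflection. This completes the frame.

\emph{Transversality.}
A tensor lies in $L$ exactly when, for all $j$, it maps $K_j''$ into $C_0+C_j$
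and $K_j'$ into $A_0+A_j$. By (1) and the definition of $C_j$ and $A_j$, we
have $T\in L$. It now suffices to show that elements of $\mathfrak gT$ take
arbitrary values on our forms, modulo $C_0$ or $A_0$ respectively.

The space $\End B$ varies the $2ps$ covectors independently. By the
surjectivity in (1), it produces arbitrary values on all forms of the first
kind. Next take an endomorphism of $C$ which kills $C_0$ and has image in
$\bigoplus_jC_j\subseteq\widetilde X^\perp$. Its contribution vanishes on every
$K_j'$, and on the forms of the first kind in every $K_j''$. On the forms of
the second kind in the $K_j''$ its contribution is arbitrary, because $T$ maps
them to a basis of $C/C_0$. Endomorphisms of $A$ handle the remaining forms in
the same way.
\end{proof}

\section{The maximal rank bound}\label{sec:proof}

We consider sequences of tensors $T$ over $\F$ whose three dimensions lie in
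$[n-E,n]$, with $E$ fixed and $n\to\infty$. A sequence of tensors is
\emph{negligible} if its rank over $\overline\F$ is $o(n^2)$. The real part of
a complex decomposable tensor has real rank at most three, so a negligible real
sequence also has real rank $o(n^2)$.

A \emph{hole} in the pair of factors $B,C$ is a sequence of subspaces
$P\subseteq B^*\otimes\overline\F$ and $Q\subseteq C^*\otimes\overline\F$ such
that $T|_{A^*\times P\times Q}$ is negligible and
\[
 \frac{\dim P}n\to\sigma>0,\qquad\frac{\dim Q}n\to\tau>0,\qquad
 \sigma+\tau\ge1 .
\]
This is an approximate version of the shrunk subspaces in \cite{IQS}. By
monotonicity, \eqref{eq:BM} bounds the rank in any format
$(an+o(n),bn+o(n),cn+o(n))$ by $\frac{abc}{a+b+c}n^2+o(n^2)$, even when $b=0$.

\begin{lemma}[Holes lower the rank]\label{lem:holes}
Suppose $R_\F(T)\ge n^2/3-o(n^2)$. Then no hole is defined over $\F$, and at
most one of the three pairs of factors has a hole.
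\end{lemma}
\begin{proof}
Let $(P,Q)$ be a hole defined over $\F$. Shrinking it and exchanging $B$ with
$C$ if necessary, assume $\sigma+\tau=1$ and $0<\sigma\le1/2$. Let
$\widetilde B$ be a complement of $P^\perp$. Up to a negligible tensor, $T$
lies in $AP^\perp C+A\widetilde BQ^\perp$. By \eqref{eq:BM},
$\limsup R_\F(T)/n^2$ is at most
\[
 \frac{1-\sigma}{3-\sigma}+\frac{\sigma^2}{1+2\sigma}
 =\frac13-\frac{\sigma(1-\sigma)(2-3\sigma)}{3(3-\sigma)(1+2\sigma)}<\frac13,
\]
a contradiction. This settles the algebraically closed case.

Let $\F=\R$, and let $(P,Q)$ be a complex hole. We pass to subsequences so that
all dimensions below, divided by $n$, converge. The tensor $T$ is negligible on
the real pairs $(P\cap\bar P,Q+\bar Q)$ and $(P+\bar P,Q\cap\bar Q)$. Their
four limiting dimensions add up to $2(\sigma+\tau)\ge2$, and neither pair is a
hole. This forces both intersections to have dimension $o(n)$, and
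$\sigma=\tau=1/2$. After shrinking by $o(n)$, we have
$P\cap\bar P=0$ and $Q\cap\bar Q=0$.

Suppose that there is also a hole $(P',S)$ in $B,A$, normalized in the same
way. Restricting $A^*$ and $C^*$ to the real subspaces $S\oplus\bar S$ and
$Q\oplus\bar Q$ changes the rank by $o(n^2)$. The restricted tensor is
$2\operatorname{Re}(T_1+T_2)$, where
\[
 T_1=T|_{S\times B^*\times Q},\qquad T_2=T|_{\bar S\times B^*\times Q}.
\]
Now $T_1$ is negligible on $P+P'$, and $T_2$ on $P+\bar P'$. Up to negligible
tensors, their middle factors are therefore $(P+P')^\perp$ and
$(P+\bar P')^\perp$. These two spaces lie in $P^\perp$ and meet in dimension
$o(n)$, so their limiting dimensions satisfy $\xi_1+\xi_2\le1/2$. By
\eqref{eq:BM} over $\C$ and concavity,
\[
 \limsup\frac{R_\R(T)}{n^2}
 \le3\Bigl(\frac{\xi_1}{4(1+\xi_1)}+\frac{\xi_2}{4(1+\xi_2)}\Bigr)
 \le\frac3{10}<\frac13 .
\]
This is again a contradiction.
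\end{proof}

By a \emph{slice} of $T$ we mean its contraction with a nonzero covector in any
one of the three factors.

\begin{lemma}[Nonsingularity]\label{lem:nonsingular}
Suppose that all slices of $T$ over $\overline\F$ have rank at least $n/20$,
and that no subsequence has a hole in $B,C$. Then, for every sufficiently large
fixed $p$, the tensor $T$ is $p$-nonsingular towards $C$ for all large $n$.
\end{lemma}
\begin{proof}
Take $p\ge E$, choose any $\Gamma\subseteq C^*$ of dimension $n_2-6p$, and
extend scalars to $\overline\F$. For $\gamma\in\Gamma^p$ put
\[
 H_u(\gamma)=\sum_{v\le u}T(A^*,\cdot,\gamma_v)\subseteq B .
\]
Let $\Sigma_d$ be the set of $\gamma\ne0$ with $\dim H_p(\gamma)=d$. For
$\gamma\in\Sigma_d$, the equation $T_\alpha^*\gamma=0$ imposes $d$ independent
linear conditions on each of the $p$ columns of $\alpha$. We will show that
every nonempty $\Sigma_d$ satisfies
\begin{equation}\label{eq:strata}
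 \dim\Sigma_d\le pd-6p^2 .
\end{equation}
The matrices $\alpha$ for which $T_\alpha^*$ is not injective on $\Gamma^p$
then form a closed cone of codimension at least $6p^2$. A general
$\mathcal X$ of dimension $5p^2+1$, which can be chosen over $\F$, meets this
cone only in zero.

For $d<n/20$ the set $\Sigma_d$ is empty. For $d=n_2$, the right side of
\eqref{eq:strata} is $\dim\Gamma^p$. If $39n/40\le d<n_2$, some nonzero
$\beta\in B^*$ annihilates $H_p(\gamma)$. Every $\gamma_u$ then lies in the
kernel of the slice at $\beta$. For $p\ge80$ this gives
\[
 \dim\Sigma_d\le n+\tfrac{19}{20}pn\le pd-n .
\]

It remains to consider $n/20\le d\le39n/40$. For $H\subseteq B$ and $\eta>0$,
let $Q_\eta(H)$ be the span of those covectors in $C^*$ whose slices have rank
at most $\eta n$ modulo $H$. The restriction of $T$ to
$A^*\times H^\perp\times Q_\eta(H)$ has rank at most $\eta n^2$. There is
$\eta\in(0,1/20)$ such that, for all large $n$ and all $d$ in our range,
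\[
 \dim Q_\eta(H)\le d-\eta n\qquad\text{whenever }\dim H\le d .
\]
Otherwise the pairs $(H^\perp,Q_\eta(H))$, with $\eta\to0$, would give a hole
along a subsequence.

Let $\gamma\in\Sigma_d$. The increment $\dim H_u(\gamma)-\dim H_{u-1}(\gamma)$
exceeds $\eta n$ for at most $1/\eta$ indices $u$. For all other indices,
$\gamma_u\in Q_\eta(H_{u-1}(\gamma))$. Fixing the exceptional indices and
choosing $\gamma_1,\dots,\gamma_p$ in order, we obtain
\[
 \dim\Sigma_d\le n/\eta+p(d-\eta n)\le pd-n
\]
for $p\ge2/\eta^2$. Thus \eqref{eq:strata} holds for all large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound is the usual dimension count: sums of $r$ decomposable tensors
lie in a variety of dimension at most $r(n_1+n_2+n_3-2)$, and the $\F$-points
of $W$ are Zariski-dense.

For the upper bound we first record a weaker estimate. If all dimensions lie in
$[n-E,n]$, then
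\begin{equation}\label{eq:weak}
 \MaxR_\F(n_1,n_2,n_3)\le\Pi(n_1,n_2,n_3)+6n+O_E(1).
\end{equation}
Indeed, for large $n$ take any frame with $p=1260$ and $m=3$, with $s$ maximal
subject to $d_A,d_B,d_C\ge d_*$. Adding $6ps\le3n$ lines to $L$ gives $W$. So
\eqref{eq:weak} follows from Proposition~\ref{prop:absorption} and
Lemmas~\ref{lem:rules} and~\ref{lem:criterion}.

Suppose that the theorem fails for some $E$. Then there is a sequence of
tensors, with dimensions in $[n-E,n]$ and $n\to\infty$, whose \emph{excess}
$R_\F(T)-\Pi$ tends to infinity. If a slice over $\F$ has rank at most $n/10$,
then subtracting that many decomposable tensors lowers the corresponding
dimension by one. The parameter count drops by $2n/9+O_E(1)$, so the excess
grows by at least $11n/90-O_E(1)$. After $54$ such steps it would be at least
$6.6n-O_E(1)$, contrary to \eqref{eq:weak} with $E+54$ in place of $E$. The
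process therefore stops earlier. Enlarging $E$ by $54$, we may assume that all
slices over $\F$ have rank greater than $n/10$. All slices over $\overline\F$
then have rank at least $n/20$, as one sees for $\F=\R$ by taking real and
imaginary parts.

Pass to a subsequence in which each pair of factors either has a hole, or has
none along any further subsequence. By Lemma~\ref{lem:holes}, we can name the
factors so that both $B,C$ and $B,A$ are of the second sort. By
Lemma~\ref{lem:nonsingular}, there is a fixed multiple $p\ge E$ of $1260$ such
that $T$ is $p$-nonsingular towards $A$ and $C$ for all large $n$.

Put $m=p^2(5p^2+1)$, and take $d_*$ from Proposition~\ref{prop:absorption}.
Choose $s$ maximal with $\min_i n_i-2ps\ge\max(d_*,m+7p)$. Then $d_A,d_B,d_C$
are bounded along the sequence. Proposition~\ref{prop:normal} gives a frame
with $T\in L$ and $L+\mathfrak gT=W$. By Proposition~\ref{prop:absorption} and
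Lemma~\ref{lem:criterion}, $R_\F(T)\le\Pi+O(1)$. So the excess is bounded, a
contradiction.
\end{proof}

\appendix
\section{The spanning statements}\label{app:tangents}

We use the method of splitting a factor and keeping track of lines, which comes
from \cite{Lickteig,Strassen} and is developed in \cite[Section~3]{AOP}. The
proofs below work over every infinite field. In this appendix $A,B,C$ denote
arbitrary spaces, and all statements remain valid after permuting them.

\subsection*{Spans of lines}

\begin{lemma}[Splitting]\label{lem:splitting}
\leavevmode
\begin{enumerate}
\item If $\dim B=j+j'$ with integers $j,j'\ge0$, then $j\dim C$ general
$A$-lines and $j'\dim A$ general $C$-lines span $ABC$.
\item Let $A=A'\oplus A''$. Suppose that $A'BC$ and $A''BC$ are spanned by
general lines whose numbers in the three directions are $(x,y',z')$ and
$(x,y'',z'')$. Then $ABC$ is spanned by $(x,y'+y'',z'+z'')$ general lines.
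\end{enumerate}
\end{lemma}
\begin{proof}
For (1), split $B$ into parts of dimensions $j$ and $j'$, and use coordinate
lines. For (2), each line $Abc$ supplies both $A'bc$ and $A''bc$. Distribute
the other lines between the two parts.
\end{proof}

\begin{lemma}[Lines in three directions]\label{lem:three}
Put $v_0=2\cdot36^3$. Let $A,B,C$ have dimensions $k_1,k_2,d$, with $k_1,k_2$
divisible by $1260$. Let $u\in\{0,\frac13,\frac23\}$ and
$v,w\in\frac1{36}\Z$ satisfy
\[
 v,w\ge v_0,\qquad v+w=(1-u)d .
\]
Then $vk_2$ general $A$-lines, $wk_1$ general $B$-lines and $uk_1k_2$ general
$C$-lines span $ABC$.
\end{lemma}
\begin{proof}
Put $q=36$. We first treat $u=0$, assuming only that $v,w\ge q^2$ and that $q$
divides $k_1$ and $k_2$. By splitting $A$ and $B$, we reduce to $k_1=k_2=q$.
Write $v=v'+e/q$ with integers $v'$ and $0\le e<q$. Put $w'=d-1-v'$, so that
$w=w'+(q-e)/q$.

Choose bases $(a_i)$ and $(b_j)$ indexed by $\Z/q$, and independent linear
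forms $\ell_{ij}$ on $C$. The spaces $\bigcap_{i'}\ker\ell_{i'j}$ and
$\bigcap_{j'}\ker\ell_{ij'}$ have dimension $d-q\ge\max(v',w')$, and their sum
is $\ker\ell_{ij}$. Choose general subspaces $V_j$ of the former and $U_i$ of
the latter, of dimensions $v'$ and $w'$. Then $V_j\oplus U_i=\ker\ell_{ij}$ for
all $i,j$. The spaces $Ab_jV_j$ and $a_iBU_i$ use $v'q$ and $w'q$ lines in
total. The quotient by them has one coordinate for each pair $(i,j)$, given by
$a_ib_jc\mapsto\ell_{ij}(c)$.

For $h\in\Z/q$, choose $c_h$ with $\ell_{ij}(c_h)=1$ if $i+j=h$, and
$\ell_{ij}(c_h)=0$ otherwise. Each of the lines $A(\sum_jb_j)c_h$ and
$(\sum_ia_i)Bc_h$ maps onto the span of the coordinates with $i+j=h$. Use the
first for $e$ values of $h$, and the second for the other $q-e$. This proves
the case $u=0$.

Now let $u>0$. Choose an integer $d'\in[q^3,q^3+q)$ with
$v-d'/q\in(1-u)\Z$. There are then integers $d_1,d_2\ge0$ with $d=d'+d_1+d_2$
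and
\[
 v=\frac{d'}q+(1-u)d_1,\qquad w=\Bigl(1-u-\frac1q\Bigr)d'+(1-u)d_2 .
\]
Split $C$ into parts of dimensions $d',d_1,d_2$. Each part receives all the
$C$-lines. Give the second part $(1-u)d_1k_2$ of the $A$-lines, and the third
$(1-u)d_2k_1$ of the $B$-lines. Both are spanned, by
Lemma~\ref{lem:splitting}(1).

In the first part, split $A=A'\oplus A''$ with $\dim A'=uk_1q/(q-1)$. Both
dimensions are divisible by $q$. Assign all
$uk_1k_2=(1-1/q)k_2\dim A'$ of the $C$-lines to $A'$. With the $d'k_2/q$
remaining $A$-lines, they span that piece by Lemma~\ref{lem:splitting}(1). The
number of remaining $B$-lines is $(1-1/q)d'\dim A''$. Assign them to $A''$, and
apply the case $u=0$ with $d'/q$ and $(1-1/q)d'$ in place of $v$ and $w$.
\end{proof}

\subsection*{Tangent spaces in a cube}

In characteristic zero, the next statement is among the small cases treated in
\cite[Section~3]{AOP}.

\begin{lemma}[Nine lines]\label{lem:nine}
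Three general lines in each direction span $\F^3\otimes\F^3\otimes\F^3$.
\end{lemma}
\begin{proof}
Index the bases by $\Z/3$, write $e_{ijl}=e_ie_je_l$, and consider the lines
\[
 Ae_ie_i,\qquad(e_i+te_{i+1})B(e_{i+1}+te_{i+2}),\qquad e_i(e_i+te_{i+1})C .
\]
For $t=0$ they contain all coordinate tensors except $e_{010}$, $e_{012}$,
$e_{101}$, and their images under a simultaneous shift of the indices. For
every $t$, their span contains
\begin{align*}
 e_0(e_0+te_1)e_0-e_{000}&=te_{010},\\
 (e_0+te_1)e_1(e_1+te_2)-(e_0+te_1)e_1e_1&=te_{012}+t^2e_{112},\\
 (e_0+te_1)e_0(e_1+te_2)-e_0(e_0+te_1)e_1
   &=t(e_{101}+e_{002}-e_{011})+t^2e_{102},
\end{align*}
and the shifts of these vectors. Dividing them by $t$, we obtain vectors that
are polynomial in $t$ and supply the missing coordinates at $t=0$. Hence the
lines span for general $t$.
\end{proof}

\begin{lemma}[Tangent spaces with additional lines]\label{lem:cube}
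Let $A,B,C$ have dimension $k$ divisible by $3$, and let $B'\subseteq B$ be a
nonzero subspace. The tangent spaces at $k^2/3$ general decomposable tensors,
together with $2k/3$ general lines $abC$ with $b\in B'$, span $ABC$.
\end{lemma}
\begin{proof}
Write $k=3t$ and fix a nonzero $b\in B'$. Split each factor into
three-dimensional parts indexed by $\Z/t$, so that $b$ has a nonzero component
in every part of $B$. Place three general decomposable tensors in each block
$A_iB_jC_l$ with $i+j+l=0$. Any other block receives three lines in each
direction, coming from three different occupied blocks. It is spanned, by
Lemma~\ref{lem:nine}.

In an occupied block, the three tensors $a_\mu b_\mu c_\mu$ determine bases of
the three parts. The quotient by their tangent spaces has as a basis the six
tensors $a_\lambda b_\mu c_\nu$ with distinct indices. By generality, all
coordinates of the component of $b$ in the basis $(b_\mu)$ are nonzero. For
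each $\nu$, the map $a\mapsto abc_\nu$ therefore sends $A_i$ onto the span of
the two basis tensors ending in $c_\nu$. So two lines $abC$ with general
$a\in A_i$ complete every occupied block with first index $i$. Altogether this
uses $2t$ lines.
\end{proof}

\end{document}
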